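\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\scl}{{\rm sc}}
\newcommand{\Prob}{\mathop{\mathrm{Prob}}\nolimits}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\diag}{\mathop{\mathrm{diag}}\nolimits}
\newcommand{\Ac}{\mathscr{A}}
\newcommand{\Bc}{\mathscr{B}}
\newcommand{\Ec}{\mathscr{E}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}

\title[Coupling theorem for the spectrum of Wigner matrices]{Coupling theorem for the whole spectrum\\ of Wigner matrices with discrete or continuous entries}
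\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We couple a real Wigner matrix with the Gaussian orthogonal ensemble so that, after an explicit cubic change of variable, all their eigenvalues agree up to a polynomially small fraction of the mean spacing. The entries only need finite moments and may be random signs. The main tool is a large deviation theorem for eigenvectors, at a speed higher than $n\log n$. As an application, the graphs with $n$ vertices have at least $n^{cn}$ distinct spectra.
\end{abstract}

\maketitle

\noindent {\bf Classification AMS 2020 :} 60B20, 60F10, 05C50.

\medskip

\noindent {\bf Keywords :} Wigner matrix, universality, coupling, large deviation theorem, spectrum of a graph.

\section{Introduction}

Let $M_n=(\xi_{ij})$ be a real symmetric $n\times n$ matrix whose entries on and above the diagonal are independent. We assume that
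\begin{enumerate}
\item the $\xi_{ij}$ with $i<j$ are copies of a variable $\xi$ of mean $0$ and variance $1$;
\item the $\xi_{ii}$ are copies of a variable of mean $0$, which may vanish identically;
\item these two variables do not depend on $n$ and have finite moments of all orders.
\end{enumerate}
Put $W_n:=n^{-1/2}M_n$ and $\kappa:=\E\xi^4-3$. When the entries are Gaussian, with variance $2$ on the diagonal, we write $G$ for $M_n$ and $H_n$ for $W_n$. This is the {\it Gaussian orthogonal ensemble (GOE)}. The eigenvalues of a symmetric matrix $A$ are denoted by $\lambda_1(A)\leq\cdots\leq\lambda_n(A)$.

The local semi-circle law locates the zeros of the polynomial $Q_{W_n}(z):=\det(z-W_n)$. Dinh \cite{Dinh} proved, by potential theory and with only four moments, that they follow the semi-circle distribution $\mu_\scl$ down to the scale $\sqrt{(\log n)/n}$. Under our hypotheses, Erd\H os--Yau--Yin \cite{EYY} locate each zero in the bulk up to $n^{-1+\eps}$. A deterministic prediction cannot go below the mean spacing $1/n$, since the zeros fluctuate by more than that.

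Our aim is to go below the mean spacing, for all the zeros at once, using a random prediction given by the GOE. The main result is the following.

\begin{theorem}\label{th_main}
There is a universal constant $c>0$ with the following property. For $n$ large enough, one can define $W_n$ and $H_n$ on the same probability space so that
$$\Prob\Big\{\max_{1\leq k\leq n}\big|\lambda_k(W_n)-T_n(\lambda_k(H_n))\big|>n^{-1-c}\Big\}\leq n^{-c},$$
where
$$T_n(x):=x+{1\over n}\Big[\tr W_n-\tr H_n+{\tr W_n^2-\tr H_n^2\over 2}\,x+{\kappa\over 4}(x^3-2x)\Big].$$
\end{theorem}

Note that the coefficients in the brackets are bounded in probability. The three corrections are needed because the limit laws of the centered traces of $W_n$, $W_n^2$ and $W_n^4$ depend on the entries, see \cite{BY,LP}. The theorem says that no other dependence is visible at the precision $n^{-1-c}$. For instance, after decreasing $c$, all the $n-1$ gaps of $W_n$ agree with those of $H_n$ up to $n^{-1-c}$.

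Universality for a bounded number of eigenvalues is well understood, see Erd\H os--Schlein--Yau \cite{ESY}, Tao--Vu \cite{TV}, Bourgade--Erd\H os--Yau--Yin \cite{BEYY} and Bourgade--Huang \cite{BH}. The results closest to Theorem \ref{th_main} are the homogenization theorems for the Dyson Brownian motion in \cite{BEYY}, Bourgade \cite{Bourgade} and Landon--Xian \cite{LX}. They couple many eigenvalues below the mean spacing, but for matrices with a Gaussian component, and they extend to smooth densities by the reverse heat flow. For discrete entries, comparison with such matrices has been carried out one statistic at a time: see Landon--Lopatto--Marcinek \cite{LLM} for the largest gaps, Bourgade--Lopatto--Zeitouni \cite{BLZ} for the maximum of the characteristic polynomial, and Zhang \cite{Zhang} for gaps below the mean spacing when the entries take sufficiently many values. To our knowledge, no coupling of the whole spectrum with error $o(1/n)$ was known for any discrete law.

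For discrete entries, such a coupling forces the characteristic polynomial to take very many values.

\begin{theorem}\label{th_poly}
There is a universal constant $c>0$ such that, for $n$ large enough and for every family $\Fc$ of at most $n^{cn}$ polynomials, we have $\Prob(Q_{W_n}\in\Fc)\leq n^{-c}$.
\end{theorem}

Both theorems apply to symmetric matrices of random signs, and to the centered and normalized adjacency matrix of the Erd\H os--R\'enyi graph $G(n,p)$ with $0<p<1$ fixed. Here is a consequence for the spectra of adjacency matrices.

\begin{corollary}\label{cor_graph}
There is a constant $c>0$ such that, for $n$ large enough, the simple graphs with $n$ vertices have at least $n^{cn}$ distinct spectra.
\end{corollary}

The earlier lower bounds that we know are exponential in $n$; see Koval--Kwan \cite{KK}, who show that exponentially many graphs are even determined by their spectra. Note that our constants $c$ are small. We have not tried to optimize them or to reach the four moment hypothesis of \cite{Dinh}.

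Let us explain the main difficulty. Changing one entry of $M_n$ moves its spectrum, as a point of $\R^n$, by about $n^{-1/2}$. Adding $\sqrt t\,G$ smooths a function of the spectrum at the Euclidean scale $\sqrt t$. So the Lindeberg method stops at $t=1/n$, where the noise still moves each eigenvalue by a full spacing. To go further, we use the direction in which the spectrum moves. This direction is given by the eigenvectors, while the rounded spectrum contains only $O(n\log n)$ bits. We will show that so few bits cannot predict it. The use of a test function to produce a predictor with a short description is borrowed from Trevisan's work on randomness extractors \cite{Trevisan}.

\medskip

The plan is the following. Section \ref{section_vectors} contains the large deviation theorem for eigenvectors. In Section \ref{section_smooth} we use it to give $M_n$ a Gaussian component while hardly moving its spectrum. The results stated above are proved in Section \ref{section_GOE}.

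\section{Large deviation theorem for eigenvectors}\label{section_vectors}

We first fix the notations. Throughout, $\eps>0$ is a sufficiently small universal constant and $n$ is large. We write $a\lesssim b$ if $a\leq n^{C\eps}b$ for a universal constant $C$ independent of $\eps$. An event is {\it overwhelming} if its probability is $1-O(n^{-D})$ for every $D$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$. We put $v:=\lceil n^{1/4}\rceil$.

A random matrix $A$ is {\it admissible} if it is as $M_n$, except that the off-diagonal variance may be any number in $[1/2,1]$ and that the two laws may depend on $n$, each moment being bounded uniformly in $n$. Our estimates are uniform given these bounds.

Let $m(z):=\int(x-z)^{-1}d\mu_\scl(x)$, so that $|z+m(z)|=|m(z)|^{-1}\geq 1$. Let $\gamma_k\in[-2,2]$ be the $k/n$-quantile of $\mu_\scl$ and $\hat k:=\min(k,n+1-k)$. We will use the local semi-circle law and the rigidity theorem, see \cite{BK,EYY}. They say that if $A$ is admissible with variance $1$ and $R(z):=(n^{-1/2}A-z)^{-1}$, then for every $\delta>0$ the following event is overwhelming: for all $i,j,k$ and all $z=E+i\eta$ with $|E|\leq 5$ and $n^{\delta-1}\leq\eta\leq 5$,
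\begin{equation}\label{eq_local}
|R_{ij}(z)-\delta_{ij}m(z)|\leq n^\delta(n\eta)^{-1/2}\quad\text{and}\quad |\lambda_k(n^{-1/2}A)-\gamma_k|\leq n^{\delta-2/3}\,\hat k^{-1/3}.
\end{equation}

For $S\subset\{1,\ldots,n\}$, let $P_S$ be the projection onto $\R^S$ and $A[S]$ the minor obtained by deleting the rows and columns in $S$. Let $\Pi_I(A)$ be the spectral projection associated with $I\subset\R$. We say that a symmetric matrix $A$ is {\it regular} if $\max|A_{ij}|\leq n^\eps$, $\|A\|\leq 3\sqrt n$ and
\begin{equation}\label{eq_regular}
\|P_S\Pi_I(A)\|^2\leq n^{\eps-1}\big(\sqrt n\,|I|+|S|\big)
\end{equation}
for all intervals $I$ and all $S$ with $|S|\in\{1,v\}$. In particular, the coordinates of its unit eigenvectors are bounded by $n^{(\eps-1)/2}$, and an interval of length $n^{-1/2}$ contains at most $2n^\eps$ of its eigenvalues.

\begin{lemma}\label{lemma_regular}
An admissible matrix is regular with overwhelming probability.
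\end{lemma}
\proof
Only \eqref{eq_regular} needs a proof. We will get it with $Cn^{\eps/2}$ in place of $n^\eps$, so we can rescale the variance to $1$. We condition the entries to be at most $n^{\eps/10}$ in modulus. This keeps them independent and changes their means and variances by $O(n^{-D})$.

Fix $S$ and $z=E+i\eta$ with $|E|\leq 5$ and $\eta:=|S|n^{\eps/2-1}$. Let $Y$ be the block $S^c\times S$ of $A$ and $R':=(n^{-1/2}A[S]-z)^{-1}$. Schur's formula gives
$$R(z)_{SS}=\big(n^{-1/2}A_{SS}-z-n^{-1}Y^TR'Y\big)^{-1}.$$
On the event \eqref{eq_local} with $\delta=\eps/10$, interlacing gives $n^{-1}\tr R'=m(z)+o(1)$ for all $S$ and $E$. Fix a minor with this property. Then $\|R'\|\leq 1/\eta$ and $\|R'\|_2^2\leq 2n/\eta$. For a unit vector $y\in\R^S$, the coordinates of $Yy$ are independent with subgaussian norm $O(n^{\eps/10})$. The Hanson--Wright inequality \cite{RV} yields
$$\Prob\big\{|n^{-1}y^TY^TR'Yy-m(z)|>1/20\big\}\leq 4\exp\big(-c|S|n^{\eps/10}\big).$$
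We can sum this bound over all $S$, over $E\in\eta\Z\cap[-5,5]$ and over a $1/4$-net of $9^{|S|}$ vectors $y$. Since $\|A_{SS}\|=o(\sqrt n)$, we get $\|R(z)_{SS}\|\leq 2$ for all these $S$ and $E$ with overwhelming probability. Hence $\|P_S\Pi_I(A)P_S\|\leq 4\eta$ for $I=\sqrt n\,[E-\eta,E+\eta]$. It remains to cover a general interval by such intervals.
\endproof

From now on, $A$ is admissible. We choose measurably an orthonormal basis $u_1,\ldots,u_n$ of eigenvectors associated with $\lambda_1(A),\ldots,\lambda_n(A)$. Let $\ell(A)\in\R^n$ be the list of eigenvalues rounded down to $n^{-10}\Z$. It takes $e^{O(n\log n)}$ values on regular matrices.

Let $\Omega$ be the event that $A$ is regular and that $\Prob(A\text{ is regular}\mid A[S])\geq e^{-n}$ for every $S$ with $|S|=v$. The probability that $A$ is regular but not in $\Omega$ is at most $n^ve^{-n}$. So $\Omega$ is overwhelming. The next theorem bounds the probability that $v$ coordinates of the eigenvectors are correlated with a given guess.

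\begin{theorem}\label{th_vectors}
Fix $\ell\in\R^n$, a set $S$ with $|S|=v$, and vectors $w_1,\ldots,w_n\in\R^S$ of norm at most $1$. Then
$$\Prob\Big\{A\in\Omega,\quad \ell(A)=\ell,\quad \sum_k(u_k\cdot w_k)^2\geq vn^{-1/30}\Big\}\leq\exp\big(-n^{41/40}\big).$$
\end{theorem}
\proof
Call this event $\Bc$. Let ${\bf 1}_S$ be the indicator vector of $S$. Since $\sum_k(u_k\cdot{\bf 1}_S)^2=v$, we can assume that each $w_k$ is orthogonal to ${\bf 1}_S$, provided that we divide the threshold by $4$. We condition on a minor $A[S]$ for which $A$ is regular with probability at least $e^{-n}$. At most $nv$ independent entries remain. Define
$$\theta:=n^{-1/9},\qquad L:=vn^{-1/27},\qquad I_k:=\big[\ell_k-2Ln^{-1/2},\ \ell_k+2Ln^{-1/2}\big].$$

The average of $w_kw_k^T$ over the permutations of $S$ is at most $P_S/(v-1)$. So, for a regular matrix $A'$, the average of $\sum_k|\Pi_{I_k}(A')w_k|^2$ over the conjugates of $A'$ by these permutations is at most $10n^\eps L$, by \eqref{eq_regular} applied to singletons. Conjugation preserves regularity and the conditional law. By Markov's inequality, the set $\Ac$ of regular matrices $A'$ with the given minor such that
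\begin{equation}\label{eq_near}
\sum_k|\Pi_{I_k}(A')w_k|^2\leq 20n^\eps L
\end{equation}
has conditional probability at least $e^{-n}/2$.

We claim that if $A\in\Bc$ has the given minor and $A'\in\Ac$, then $\Delta:=A'-A$ satisfies $\|\Delta\|_2^2>\theta nv$. Suppose the contrary, and write $\lambda_k:=\lambda_k(A)$. For $\rho\in\{L,2L,4L,\ldots\}$ with $\rho\leq 6n$, let $\Pi_{k,\rho}$ be the spectral projection of $A'$ associated with $\{x:\rho<\sqrt n\,|x-\lambda_k|\leq 2\rho\}$. Then
$$u_k=u_k^0+\sum_\rho\Pi_{k,\rho}u_k,$$
where $u_k^0$ has norm at most $1$ and lies in the range of $\Pi_{I_k}(A')$. By \eqref{eq_near}, we have $\sum_k(u_k^0\cdot w_k)^2\lesssim L$.

To treat the other terms, write $\Delta=P_S\Delta+\Delta'P_S$ with $\Delta':=(1-P_S)\Delta$. The regularity of $A'$ gives
$$\sum_k|\Pi_{k,\rho}P_S\Delta u_k|^2\lesssim{\rho+v\over n}\|\Delta\|_2^2.$$
If $u_l',\lambda_l'$ are the eigenvectors and eigenvalues of $A'$, the regularity of $A$ gives
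$$\sum_k|\Pi_{k,\rho}\Delta'P_Su_k|^2\leq\sum_l\ \sum_{k:\,\sqrt n|\lambda_k-\lambda_l'|\leq 2\rho}\big(u_k\cdot P_S\Delta'^Tu_l'\big)^2\lesssim{\rho+v\over n}\|\Delta\|_2^2.$$
Since $(A'-\lambda_k)u_k=\Delta u_k$, we have $|\Pi_{k,\rho}u_k|\leq\sqrt n\,\rho^{-1}|\Pi_{k,\rho}\Delta u_k|$. We also have $|\Pi_{k,\rho}w_k|^2\lesssim(\rho+v)/n$. Therefore
$$\sum_k(\Pi_{k,\rho}u_k\cdot w_k)^2\lesssim\Big({\rho+v\over n}\Big)^2{n\over\rho^2}\,\theta nv\lesssim{\theta v^3\over L^2}=L.$$
There are $O(\log n)$ values of $\rho$. Hence $\sum_k(u_k\cdot w_k)^2\lesssim vn^{-1/27}$, which contradicts $A\in\Bc$. This proves the claim.

The entries of regular matrices are bounded by $n^\eps$. So the Hamming distance between $\Ac$ and $\Bc$ is at least $h:=\theta nv/(8n^{2\eps})$. On a product of $N$ probability spaces, the Hamming distance $f$ to $\Ac$ satisfies $\E e^{sf}\,\E e^{-sf}\leq e^{s^2N/4}$, by the Azuma--Hoeffding inequality. Optimizing in $s$, we see that the product of the conditional probabilities of $\Ac$ and $\Bc$ is at most
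$$\exp\big(-h^2/(nv)\big)\leq\exp\big(-n^{1+1/36-4\eps}/64\big).$$
The theorem follows.
\endproof

\section{Smoothing below the mean spacing}\label{section_smooth}

For two random symmetric matrices, define
$$\dist(X,Y):=\inf\E\max_k|\lambda_k(X)-\lambda_k(Y)|,$$
the infimum being over all couplings. Put $\omega:=n^{-1/64}$ and $t_0:=n^{-1-1/128}$. In this section, $G$ is independent of all other variables. We will prove the following result.

\begin{proposition}\label{prop_smooth}
For $t_0\leq t\leq 1/5$, there is an admissible matrix $A$ with $\E A_{12}^2=1+t_0-t$ and $\E A_{12}^4=\E\xi^4+O(t)$ such that
$$\dist\big(M_n,A+\sqrt t\,G\big)\lesssim n^{-1/2}\big(n^{-1/256}+\sqrt t\big).$$
\end{proposition}

We equip the symmetric matrices with the product $\langle X,Y\rangle:={1\over 2}\tr XY$ and the associated norm $|\cdot|$, for which $G$ is a standard Gaussian vector. An {\it edge} is a pair $e=\{i,j\}$ with $i\neq j$. The matrices $B_e:=E_{ij}+E_{ji}$ are orthonormal, and $\partial_e$ denotes the derivative in the direction $B_e$.

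By Kantorovich duality and Weyl's inequality, it suffices to compare the expectations of a function $\psi$ of the spectrum such that $|\psi(X)-\psi(Y)|\leq\|X-Y\|$. Fix such a function. Its gradient $F$ satisfies $|\langle F,V\rangle|\leq\|V\|$ almost everywhere. The function
$$\Phi_t(X):=\E\psi(X+\sqrt t\,G)$$
is smooth and depends only on the spectrum of $X$. Define $\Ec_t(Z):=\exp\big(t^{-1/2}\langle Z,G\rangle-|Z|^2/(2t)\big)$. Shifting the Gaussian measure gives
\begin{equation}\label{eq_shift}
D\Phi_t(X+Z)[V]=\E\big[\langle F(X+\sqrt t\,G),V\rangle\,\Ec_t(Z)\big].
\end{equation}
Differentiating at $Z=0$, we obtain
\begin{equation}\label{eq_crude}
\big|D^{r+1}\Phi_t(X)[V_0,\ldots,V_r]\big|\leq C_r\,t^{-r/2}\,\|V_0\|\,|V_1|\cdots|V_r|.
\end{equation}

Let $A$ be regular, $\ell:=\ell(A)$, $\Lambda:=\diag(\lambda_k(A))$, and let $U$ be the matrix with columns $u_k$. Cut $\{1,\ldots,n\}$ between $k$ and $k+1$ whenever $\ell_{k+1}-\ell_k\geq n^{-1/2-2\eps}$. The resulting {\it blocks} depend only on $\ell$, and by regularity each has at most $2n^\eps$ elements. Regularity also gives, for $z\in\mathbb C$ and $j=1,2$,
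\begin{equation}\label{eq_sum}
\sum_{k:\,|\lambda_k-z|\geq n^{-1/2-2\eps}/3}|\lambda_k-z|^{-j}\lesssim n^{j/2}.
\end{equation}
The next lemma is Kato's reduction \cite{Kato}, with the bounds that we need.

\begin{lemma}\label{lemma_block}
Let $A$ be regular and let $B$ be one of the matrices $B_e$ or $E_{ii}$. There is a smooth family of block-diagonal symmetric matrices $Z(x)$, $|x|\leq 2n^\eps$, such that $\Lambda+Z(x)$ and $A+xB$ have the same spectrum, $Z(0)=0$, $Z'(0)$ is the block-diagonal part of $U^TBU$, and
$$\|Z^{(j)}(x)\|\lesssim n^{-(j+1)/2},\qquad |Z^{(j)}(x)|\lesssim n^{-j/2}\qquad\text{for }1\leq j\leq 4.$$
\end{lemma}
\proof
Write $U^TBU=YJY^T$, where $\|J\|=1$ and the one or two columns of $Y$ are rows of $U$. Put $R_x(z):=(\Lambda+xYJY^T-z)^{-1}$. Fix a block and let $\Gamma$ be the curve at distance $n^{-1/2-2\eps}/3$ from the convex hull of its eigenvalues. Its length is at most $n^{-1/2}$. On $\Gamma$, \eqref{eq_sum} gives $\|Y^TR_0Y\|\lesssim n^{-1/2}$ and $\|R_0Y\|\lesssim 1$. If $C_0$ is a large universal constant, then
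$$R_x-R_0=-xR_0YJ(1+xY^TR_0YJ)^{-1}Y^TR_0$$
is holomorphic in the complex disc $|x|\leq n^{1/2-C_0\eps}$ and has norm $\lesssim|x|$. Increasing $C_0$, we get that $P_x:=-{1\over 2\pi i}\oint_\Gamma R_x(z)dz$ satisfies $\|P_x-P_0\|\leq 1/2$ on this disc.

On the range of $P_0$, define $N_x:=P_0P_xP_0$ and
$$K(x):=N_x^{-1/2}P_0P_x(\Lambda+xYJY^T)P_0N_x^{-1/2}.$$
For real $x$, the map $P_xN_x^{-1/2}$ is an isometry from the range of $P_0$ onto that of $P_x$. So $K(x)$ is symmetric and its eigenvalues are those of $A+xB$ inside $\Gamma$. Let $\lambda$ be an eigenvalue of $A$ in the block. Integrating $(z-\lambda)R_x(z)$ over $\Gamma$ shows that $\|K(x)-\lambda\|\lesssim n^{-1/2}$ on the disc. The derivative $\dot P$ of $P_x$ at $0$ satisfies $P_0\dot PP_0=0$, and hence $K'(0)=P_0U^TBUP_0$.

Let $Z(x)$ be the direct sum of the matrices $K(x)-K(0)$. Cauchy's inequalities give the first bound, and the second follows from $|\cdot|\leq\sqrt n\,\|\cdot\|$.
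\endproof

Let $V_e$ denote the block-diagonal part of $U^TB_eU$. Its entries are bounded by $2n^{\eps-1}$. Take $e$ uniform and independent of $A$, and let $\nu_\ell$ be the law of $V_e$ conditioned on $A\in\Omega$ and $\ell(A)=\ell$. For $A\in\Omega$, we say that an edge $e$ is {\it predictable} if
$$\nu_{\ell(A)}\big\{V:\ n|\langle V_e,V\rangle|>\omega\big\}>e^{-\sqrt n}.$$

\begin{lemma}\label{lemma_predict}
The probability that $A\in\Omega$ and that a uniform edge is predictable is $O(n^{-3/4})$.
\end{lemma}
\proof
It is enough to bound by $e^{-n}$ the probability that $A\in\Omega$ and some vertex belongs to $v$ predictable edges. Let $a_i\in\R^n$ be the $i$-th row of $U$. For a block-diagonal symmetric $V$, we have $\langle V_{\{i,j\}},V\rangle=a_i\cdot Va_j$.

Fix $\ell$, a vertex $j$, a set $S\not\ni j$ with $|S|=v$ and a vector $b$. Consider the event $\Bc$ that $A\in\Omega$, $\ell(A)=\ell$, the rounding of $a_j$ to $n^{-10}\Z^n$ is $b$, and $\{i,j\}$ is predictable for all $i\in S$. There are $e^{O(n\log n)}$ nonempty events of this form.

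Let $\tilde V_i$, $i\in S$, be independent samples of $\nu_\ell$, independent of $A$. Given $A\in\Bc$, with probability at least $e^{-v\sqrt n}$ there are signs $s_i$ such that $s_i\,a_i\cdot n\tilde V_ib\geq\omega/2$ for all $i\in S$. The coordinates of $n\tilde V_ib$ are bounded by $n^{3\eps-1/2}$. So the vectors $w_k\in\R^S$ defined by
$$w_k(i):=s_i\,n^{1/2-3\eps}v^{-1/2}(n\tilde V_ib)_k$$
have norm at most $1$. They satisfy $\sum_ku_k\cdot w_k\geq{1\over 2}\omega n^{-3\eps}\sqrt{nv}$. By the Cauchy--Schwarz inequality, $\sum_k(u_k\cdot w_k)^2\geq vn^{-1/30}$.

Once the samples and the signs are fixed, the $w_k$ do not depend on $A$. Theorem \ref{th_vectors} then gives $\Prob(\Bc)\leq 2^ve^{v\sqrt n}\exp(-n^{41/40})$. Summing over the events $\Bc$ gives the result.
\endproof

We now pass from the overlap of two independent copies to a bound on an average. A similar computation of Gaussian likelihood ratios is used by Zhai \cite{Zhai}.

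\begin{lemma}\label{lemma_Gauss}
Let $(a,Z,V_1,\ldots,V_r)$ be a bounded random element, where $a$ is real and the other components are symmetric matrices. Let $\E'$ be the expectation over it, and denote an independent copy by a tilde. For $p\geq 2$, we have
$$\Big\|\E'\big(a\,D^r\Ec_t(Z)[V_1,\ldots,V_r]\big)\Big\|_{L^p(G)}^2\leq C_{p,r}\,t^{-r}\,\E\Big(|a\tilde a|\,e^{2p|\langle Z,\tilde Z\rangle|/t}\prod_{i=1}^r|\langle V_i,\tilde V_i\rangle|\Big).$$
\end{lemma}
\proof
Put $\tau:=t/(p-1)$. The Ornstein--Uhlenbeck operator with correlation $(p-1)^{-1/2}$ sends $\Ec_\tau(Z)$ to $\Ec_t(Z)$. By Nelson's theorem it is a contraction from $L^2$ to $L^p$, see \cite{Janson}. So it suffices to bound the $L^2$ norm with $\tau$ in place of $t$, and by scaling we can take $\tau=1$.

The Wiener chaos isometry sends $\Ec_1(Z)$ to $\bigoplus_kZ^{\otimes k}/\sqrt{k!}$. The component of degree $k+r$ of its derivative is $\sqrt{(k+r)!}/k!$ times the symmetrization of $V_1\otimes\cdots\otimes V_r\otimes Z^{\otimes k}$. Symmetrization does not increase the norm. So the squared $L^2$ norm of the average is at most
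$$\sum_k{(k+r)!\over k!^2}\,\E\Big(a\tilde a\,\langle Z,\tilde Z\rangle^k\prod_i\langle V_i,\tilde V_i\rangle\Big).$$
We conclude using $(k+r)!\leq 2^{k+r}k!\,r!$.
\endproof

Here is the central estimate. Let $A^{e,x}$ be the matrix $A$ with its two entries at $e$ replaced by $x$.

\begin{proposition}\label{prop_fourth}
If $A$ is admissible, $t_0\leq t\leq 1$ and $|x|\leq n^\eps$, then
$$\Big|\sum_e\E\,\partial_e^4\Phi_t(A^{e,x})\Big|\lesssim n^{-1/2}t^{-1}\big(n^{-1/256}+\sqrt t\big).$$
\end{proposition}
\proof
Take $e$ uniform. We have to bound the expectation by $n^{-5/2}t^{-1}(n^{-1/256}+\sqrt t)$. By \eqref{eq_crude}, the complement of $\Omega$ is negligible. On $\Omega$, apply Lemma \ref{lemma_block} to $B_e$ and evaluate $Z$ and its derivatives at the point $x-A_e$, where $A_e$ is the entry of $A$ at $e$. By the chain rule, $\partial_e^4\Phi_t(A^{e,x})$ is a fixed linear combination of the terms
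\begin{equation}\label{eq_term}
D^{r+1}\Phi_t(\Lambda+Z)\big[Z^{(j_0)},\ldots,Z^{(j_r)}\big],\qquad j_i\geq 1,\quad j_0+\cdots+j_r=4.
\end{equation}
By \eqref{eq_crude}, each of them is $\lesssim n^{-5/2}t^{-3/2}$. So by Lemma \ref{lemma_predict}, predictable edges contribute $\lesssim n^{-5/2}t^{-1}n^{-1/5}$. We can also replace $\Lambda$ by $\diag(\ell(A))$ in \eqref{eq_term}, at a cost $O(n^{-10}t^{-2})$.

Condition on $A\in\Omega$ and $\ell(A)=\ell$, and let $\E'$ be the conditional expectation over $(A,e)$. Let $\chi$ be the indicator that $e$ is not predictable. By \eqref{eq_shift}, the remaining contribution of \eqref{eq_term} is
$$\E\big\langle F(\diag(\ell)+\sqrt t\,G),\,\Xi\big\rangle,\quad\text{where}\quad\Xi:=\E'\Big(\chi\,Z^{(j_0)}\,D^r\Ec_t(Z)\big[Z^{(j_1)},\ldots,Z^{(j_r)}\big]\Big).$$
Note that the argument of $F$ no longer depends on $(A,e)$. The matrix $\Xi$ is a function of $G$ and is block-diagonal. So, with $p:=1/\eps$, this contribution is bounded by
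$$\E\|\Xi\|\leq 2n^\eps\,\E\max_{k,l}|\Xi_{kl}|\lesssim\max_{k,l}\|\Xi_{kl}\|_{L^p(G)}.$$

We apply Lemma \ref{lemma_Gauss} with $a:=\chi Z^{(j_0)}_{kl}$. Let $\tilde V:=\tilde Z'(0)$, which has law $\nu_\ell$, and put
$$q:=n|\langle V_e,\tilde V\rangle|\qquad\text{and}\qquad\hat q:=q+n^{-1/2}.$$
We have $\langle V_e,\tilde V\rangle=\langle B_e,U\tilde VU^T\rangle$ and $|\tilde V|^2\lesssim 1/n$. Bessel's inequality for the family $(B_e)$ therefore gives $\E\hat q^2\lesssim 1/n$. By Lemma \ref{lemma_block}, $|Z'(y)-Z'(0)|\lesssim 1/n$ for $|y|\leq 2n^\eps$. Hence
$$|\langle Z,\tilde Z\rangle|+|\langle Z',\tilde Z'\rangle|\lesssim\hat q/n\lesssim 1/n.$$

By definition, the event $\{\chi=1,\ q>\omega\}$ has probability at most $e^{-\sqrt n}$. The exponential in Lemma \ref{lemma_Gauss} is always at most $\exp(n^{1/100})$, so this event is negligible. When $q\leq\omega$, the exponential is bounded because $\omega/(nt)\leq n^{-1/128}$. If $s$ is the number of indices $i\geq 1$ with $j_i=1$, we obtain
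$$\|\Xi_{kl}\|_{L^p(G)}^2\lesssim n^{-5}t^{-r}\,\E\big(\hat q^s\,{\bf 1}_{q\leq\omega}\big)+e^{-\sqrt n/2}.$$

If $r\leq 1$, this is $\lesssim n^{-5}t^{-1}$. If $r=2$, then $s\geq 1$ and it is $\lesssim n^{-5}t^{-2}n^{-1/2}$. If $r=3$, then $s=3$ and it is $\lesssim n^{-5}t^{-3}\omega/n\leq n^{-5}t^{-2}n^{-1/128}$. Taking square roots gives the proposition.
\endproof

\noindent
{\bf Proof of Proposition \ref{prop_smooth}.} We first add the noise $\sqrt{t_0}\,G$. The derivative $\partial_t\Phi_t$ is half the Laplacian of $\Phi_t$. We compute it at the diagonal form $\Lambda$ of a regular matrix. By \eqref{eq_shift}, the block-diagonal directions contribute at most $t^{-1/2}$ times the expected norm of the block-diagonal part of $G$, which is $\lesssim t^{-1/2}$. Let $g_k$ be the derivative of $\Phi_t$ at $\Lambda$ in the direction $E_{kk}$, so that $\sum|g_k|\leq 1$. Diagonalizing a $2\times 2$ matrix gives
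\begin{equation}\label{eq_Hessian}
\partial_{\{k,l\}}^2\Phi_t(\Lambda)=2\,{g_k-g_l\over\lambda_k-\lambda_l}\qquad\text{when }\lambda_k\neq\lambda_l.
\end{equation}
By \eqref{eq_sum}, the pairs $k,l$ in different blocks contribute $\lesssim\sqrt n$. Integrating in $t$ and using Lemma \ref{lemma_regular}, we get
\begin{equation}\label{eq_start}
|\E\Phi_{t_0}(M_n)-\E\psi(M_n)|\lesssim\sqrt{t_0}+t_0\sqrt n\lesssim n^{-1/2-1/256}.
\end{equation}

Next, we increase the noise while keeping three moments fixed. Let $\zeta$ be a bounded variable with mean $0$, variance $1$ and $\E\zeta^3=3\E\xi^3$. For $0\leq s\leq 1/4$, let $b_s\in\{0,1\}$ have mean $(1-(1-s)^3)/3$. With $\xi,\zeta,b_s$ independent, define
$$\xi_s:=(1-s)\xi+b_s\zeta\qquad\text{and}\qquad t(s):=t_0+s-s^3/3.$$
Then $\E\xi_s=0$, $\E\xi_s^2=1+t_0-t(s)$ and $\E\xi_s^3=\E\xi^3$. So the linear functional
$$\mathscr L_sf:={d\over ds}\E f(\xi_s)+{t'(s)\over 2}\E f''(\xi_s)$$
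vanishes on polynomials of degree at most $3$. By Taylor's formula, we have for every $D$
$$|\mathscr L_sf|\leq C_D\sup_x\,(1+|x|)^{-D}|f^{(4)}(x)|.$$

Let $A_s$ be the admissible matrix with the diagonal of $M_n$ and with off-diagonal entries distributed as $\xi_s$. Put $f_s(x):=\sum_e\E\Phi_{t(s)}(A_s^{e,x})$. By independence of the entries,
$${d\over ds}\E\Phi_{t(s)}(A_s)=\mathscr L_sf_s+t'(s)\sum_i\E\,D^2\Phi_{t(s)}(A_s)[E_{ii},E_{ii}].$$
By Lemma \ref{lemma_block} and \eqref{eq_crude}, the last sum is $\lesssim n^{-1/2}t(s)^{-1/2}$. Proposition \ref{prop_fourth} bounds $f_s^{(4)}(x)$ for $|x|\leq n^\eps$, and \eqref{eq_crude} bounds it by $n^4$ everywhere. Taking $D=10/\eps$, we obtain
$$\Big|{d\over ds}\E\Phi_{t(s)}(A_s)\Big|\lesssim n^{-1/2}t(s)^{-1}\big(n^{-1/256}+\sqrt{t(s)}\big).$$
It remains to integrate up to the value of $s$ for which $t(s)=t$, and to add \eqref{eq_start}.
\hfill$\square$

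\section{Coupling with the Gaussian orthogonal ensemble}\label{section_GOE}

It remains to treat matrices with a Gaussian component. In this section, $d$ is an integer with $4\leq d\leq n^{1/100}$. Let $C_k$ be the Chebyshev polynomial defined by $C_k(2\cos\theta)=2\cos k\theta$. Fix a cut-off function $\chi_d$ which equals $1$ for $|x|\leq 2+d^{-2}$, vanishes for $|x|\geq 2+2d^{-2}$ and satisfies $\chi_d^{(j)}=O(d^{2j})$. Define
$$y_k(X):=\tr\,(\chi_dC_k)(X)\qquad\text{for }1\leq k\leq d.$$
We say that $X$ is {\it rigid} if $|\lambda_k(X)-\gamma_k|\leq n^{2\eps-2/3}\hat k^{-1/3}$ for all $k$. In this case, $\sum_k(\lambda_k(X)-\gamma_k)^2\lesssim 1/n$.

The first lemma plays the role of the homogenization theorems in \cite{BEYY,Bourgade}. It says that after adding noise, only the first traces matter.

\begin{lemma}\label{lemma_traces}
Let $X,X'$ be deterministic rigid matrices and $0<t\leq 1$. The total variation distance between the laws of the spectra of $X+\sqrt t\,H_n$ and $X'+\sqrt t\,H_n$ is
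$$\lesssim t^{-1}\Big(d^{-1/24}+d^2\max_{k\leq d}|y_k(X)-y_k(X')|\Big).$$
\end{lemma}
\proof
Let $0\leq\phi\leq 1$ be a function of the spectrum and $\Phi(Y):=\E\phi(Y+\sqrt t\,H_n)$. We can assume that $X=\diag(x_k)$ and $X'=\diag(x_k')$ with ordered entries. Let $\diag(z_k)$ be a point of the segment joining them, and $g_k$ the derivative of $\Phi$ at this point in the direction $E_{kk}$. It is enough to bound $\sum g_k(x_k-x_k')$.

The derivatives of $\Phi$ are multiples of Hermite coefficients of a function bounded by $1$. So Bessel's inequality and the identity \eqref{eq_Hessian}, which also holds for $\Phi$, give
$$\sum_kg_k^2\leq{Cn\over t}\qquad\text{and}\qquad\sum_{z_k\neq z_l}\Big({g_k-g_l\over z_k-z_l}\Big)^2\leq{Cn^2\over t^2}.$$
By symmetry, $g_k=g_l$ when $z_k=z_l$. Divide the indices into $N:=\lfloor d^{1/4}\rfloor$ consecutive groups of almost equal size. In each group, the points $z_k$ are within $CN^{-2/3}$ of each other. If $\bar g_k$ is the mean of $g$ on the group of $k$, then
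$$\sum_k(g_k-\bar g_k)^2\leq Cn\,t^{-2}N^{-1/3}\qquad\text{and}\qquad|\bar g_k|\leq C\sqrt{N/t}.$$

Write $\gamma_k=2\cos\theta_k$. Each group corresponds to an interval in the variable $\theta$. The Fej\'er mean of degree $d-1$ of its indicator is a polynomial in $2\cos\theta$, and the sum of its squared errors at the points $\theta_k$ is $O(n/d)$. Combining these polynomials, we get a polynomial $q$ of degree less than $d$ such that $|q|\leq Cd/\sqrt t$ on $[-2,2]$ and
$$\sum_k(g_k-q(\gamma_k))^2\leq Cn\,t^{-2}\big(N^{-1/3}+N^3/d\big)\leq Cn\,t^{-2}d^{-1/12}.$$
By rigidity, replacing $g_k$ with $q(\gamma_k)$ in $\sum g_k(x_k-x_k')$ costs $\lesssim t^{-1}d^{-1/24}$.

Let $Q$ be the primitive of $q$ vanishing at $0$. Markov's inequality for polynomials gives $|q'|\leq Cd^3/\sqrt t$ for $|x|\leq 2+d^{-2}$. So $\sum q(\gamma_k)(x_k-x_k')$ differs from $\tr Q(X)-\tr Q(X')$ by $\lesssim d^3/(n\sqrt t)$. Finally, the coefficients of $Q$ in the basis $(C_k)$ are $O(d/\sqrt t)$. The lemma follows.
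\endproof

The second lemma is a quantitative form of the central limit theorem in \cite{BY,LP}.

\begin{lemma}\label{lemma_clt}
Let $A$ be admissible with variance $1$, and $\kappa_A:=\E A_{12}^4-3$. There are a universal constant $C_1$ and a coupling of $A$ with $H_n$ such that
$$\E\max_{3\leq k\leq d}\big|y_k(n^{-1/2}A)-y_k(H_n)-\kappa_A\delta_{k4}\big|\leq d^{C_1}n^{-1/35}.$$
\end{lemma}
\proof
Write $y:=(y_3,\ldots,y_d)$ and let $e_4$ be the unit vector of the coordinate $y_4$. Consider a function $h$ of $y$ whose partial derivatives of orders $1$ to $5$ are bounded by $1$. We write $O^*(b)$ for a quantity which is $\lesssim d^Cb$ with $C$ universal. We will show that
\begin{equation}\label{eq_clt}
\E h\big(y(n^{-1/2}A)\big)-\E h\big(y(H_n)+\kappa_Ae_4\big)=O^*(n^{-1/6}).
\end{equation}
This is enough. Indeed, smoothing a $1$-Lipschitz function at the scale $\delta=n^{-1/35}$ gives the error $O^*(\delta+\delta^{-4}n^{-1/6})$, where the first term is in fact at most $2\delta\sqrt d$. Kantorovich duality then applies.

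For $0\leq u\leq 1$, define $A_u:=\sqrt u\,A+\sqrt{1-u}\,G$ with $G$ independent of $A$, and
$$h_u(X):=h\big(y(n^{-1/2}X)+(1-u^2)\kappa_Ae_4\big).$$
We first estimate the derivatives of $y_k(n^{-1/2}X)$ at $X=A_u$. Let $z=w+1/w$ with $|w|=1-1/d$. Then $m(z)=-w$, and $z$ is at distance at least $d^{-2}$ from $[-2,2]$. With overwhelming probability, $R_{ij}(z)=-w\delta_{ij}+O^*(n^{-1/3})$ for all such $z$. This follows from \eqref{eq_local}, after moving $z$ to the height $n^{-1/3}$ if it is closer to the real line. The estimate persists if one entry is changed by at most $n^\eps$.

We have $\log\det(z-n^{-1/2}X)=-n\log w-\sum_{k\geq 1}k^{-1}w^k\tr C_k(n^{-1/2}X)$. Adding $xB_e$ to $X$, with $e=\{i,j\}$, increases this function by
$$\log\big(1+2xn^{-1/2}R_{ij}+x^2n^{-1}(R_{ij}^2-R_{ii}R_{jj})\big).$$
Expand in $x$ and extract the coefficient of $w^k$ by Cauchy's formula. For $3\leq k\leq d$, we get
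$$\partial_ey_k=O^*(n^{-5/6}),\qquad\partial_e^2y_k=O^*(n^{-4/3}),\qquad\partial_e^5y_k=O^*(n^{-5/2}),$$
$$\partial_e^3y_k=-{12k\over n^{3/2}}\oint{R_{ij}\,dw\over 2\pi i\,w^{k-1}}+O^*(n^{-13/6}),\qquad\partial_e^4y_k={48\over n^2}\delta_{k4}+O^*(n^{-7/3}).$$
For a diagonal entry, the increment is $\log(1+xn^{-1/2}R_{ii})$ and the first two bounds still hold. Since $|\sum_{i<j}R_{ij}|\leq n\|R\|=O^*(n)$, the chain rule gives
$$\sum_e\partial_e^3h_u=O^*(n^{-1/6}),\qquad\sum_e\partial_e^4h_u=24\,{\partial h\over\partial y_4}+O^*(n^{-1/3}),\qquad\partial_e^5h_u=O^*(n^{-5/2}).$$
The second derivative of $h_u$ in a diagonal entry is $O^*(n^{-4/3})$. Thanks to the cut-off, all these derivatives are bounded everywhere by a fixed power of $n$. So the exceptional events are negligible.

We now differentiate $\E h_u(A_u)$ in $u$. For an entry $\xi$ with cumulants $\kappa_j$, we use the expansion
$$\E\,\xi f(\xi)=\sum_{j=1}^3{\kappa_{j+1}\over j!}\E f^{(j)}(\xi)+O\Big(\E\big[(1+|\xi|^5)\sup_{|x|\leq|\xi|}|f^{(4)}(x)|\big]\Big),$$
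see \cite{LP}. Off the diagonal, the second order terms of $A$ and $G$ cancel. The diagonal entries contribute $O^*(n^{-1/3})$, as they have mean $0$. Hence
$${d\over du}\E h_u(A_u)=\E\Big[-2u\kappa_A{\partial h\over\partial y_4}+{\sqrt u\,\E A_{12}^3\over 4}\sum_e\partial_e^3h_u+{u\kappa_A\over 12}\sum_e\partial_e^4h_u\Big]+O^*(n^{-1/3}).$$
The first and third terms cancel up to $O^*(n^{-1/3})$. This gives \eqref{eq_clt}.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{th_main}.} Take $d:=\lfloor n^a\rfloor$ with $a:=\min\big(1/100,\,1/(70(C_1+2))\big)$, and $t:=d^{-1/48}$. We choose $\eps$ small with respect to $a$. Let $A$ be given by Proposition \ref{prop_smooth}. Put $\sigma^2:=1+t_0-t$, $X:=A/(\sigma\sqrt n)$ and $\tau:=t/\sigma^2$. If $H'$ denotes an independent copy of $H_n$, we have
\begin{equation}\label{eq_step1}
\dist\big(W_n,\ \sigma(X+\sqrt\tau\,H')\big)\lesssim\sqrt t/n.
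\end{equation}
The fourth cumulant $\kappa'$ of the off-diagonal entries of $A/\sigma$ is $\kappa+O(t)$.

Couple $X$ with a copy $H$ of $H_n$ by Lemma \ref{lemma_clt}, independently of $H'$. Define
$$P(x):=\alpha+\beta x+{\kappa'\over 4}(x^3-2x),\qquad\alpha:=y_1(X)-y_1(H),\qquad\beta:={y_2(X)-y_2(H)\over 2},$$
and $X':=H+P(H)/n$. By \eqref{eq_local}, with overwhelming probability we have $\alpha,\beta=O(n^\eps)$, and $X,X'$ are rigid. The polynomials $C_k'/k$ are orthonormal for $\mu_\scl$, and for $k=1,2,4$ they are $1$, $x$ and $x^3-2x$. So Taylor's formula and rigidity give, for $k\leq d$,
$$y_k(X')-y_k(H)=\int C_k'P\,d\mu_\scl+O(n^{-1/2})=\alpha\delta_{k1}+2\beta\delta_{k2}+\kappa'\delta_{k4}+O(n^{-1/2}).$$
On this event, the expectation of $d^2\max_k|y_k(X)-y_k(X')|$ is therefore $O(n^{-1/70})$. We apply Lemma \ref{lemma_traces} conditionally on $X$ and $H$. It shows that the spectra of $X+\sqrt\tau\,H'$ and $X'+\sqrt\tau\,H'$ can be coupled so as to coincide outside an event of probability $\lesssim t$.

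Now take $H_n:=(H+\sqrt\tau\,H')/\sqrt{1+\tau}$, which has the GOE law. Since $\sigma^2(1+\tau)=1+t_0$, we have
$$\sigma(X'+\sqrt\tau\,H')=\sqrt{1+t_0}\,H_n+\sigma P(H)/n.$$
With overwhelming probability, $\|H-H_n\|=O(\sqrt t)$. So the last matrix is at distance $\lesssim\sqrt t/n$ from $H_n+P(H_n)/n$ in operator norm. Moreover, the map $x\mapsto x+P(x)/n$ is increasing on $[-3,3]$.

We glue these couplings with the one in \eqref{eq_step1} and use the inequalities of Weyl and Markov. Put $c:=a/200$ and $\mu_k:=\lambda_k(H_n)$. Outside an event of probability $n^{-c}$, we obtain that $H_n$ is rigid, that $\alpha,\beta=O(n^\eps)$, and that
$$\lambda_k(W_n)=\mu_k+P(\mu_k)/n+O(n^{-1-c})\qquad\text{for all }k.$$
Summing these identities, and then their squares, gives
$$\tr W_n-\tr H_n=\alpha+O(n^{-c})\qquad\text{and}\qquad\tr W_n^2-\tr H_n^2=2\beta+O(n^{-c}).$$
Hence $x+P(x)/n=T_n(x)+O(n^{-1-c})$ on $[-3,3]$. The theorem follows after decreasing $c$.
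\hfill$\square$

\medskip
\noindent
{\bf Proof of Theorem \ref{th_poly}.} The eigenvalues of $G/\sqrt 2$ have a density proportional to $f(x):=e^{-|x|^2/2}\prod_{i<j}|x_i-x_j|$. The formulas of Stieltjes and Mehta \cite{Mehta} state that
$$\max f=(2e)^{-n(n-1)/4}\prod_{j=1}^nj^{j/2}\qquad\text{and}\qquad\int_{\R^n}f=(2\pi)^{n/2}\prod_{j=1}^n{\Gamma(1+j/2)\over\Gamma(3/2)}.$$
By Stirling's formula, their ratio is at most $C^n/\sqrt{n!}$. So the density of the ordered eigenvalues of $H_n$ is at most $(Cn)^n$.

Let $c<1$ be as in Theorem \ref{th_main}. Outside an event of probability $2n^{-c}$, the estimate of that theorem holds, $\|H_n\|\leq 3$, and the two random coefficients in the brackets defining $T_n$ are at most $\sqrt n$ in modulus. Round these coefficients to $n^{-1}\Z$. We get one of $O(n^3)$ deterministic maps $T$, with $T'\geq 1/2$ on $[-3,3]$, such that $|\lambda_k(W_n)-T(\lambda_k(H_n))|\leq 2n^{-1-c}$ for all $k$.

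When $T$ and $Q_{W_n}$ are given, this confines the spectrum of $H_n$ to a box of volume at most $(8n^{-1-c})^n$. Therefore
$$\Prob(Q_{W_n}\in\Fc)\leq 2n^{-c}+O(n^3)\,|\Fc|\,(8Cn^{-c})^n.$$
This proves the theorem with the constant $c/2$.
\hfill$\square$

\medskip
\noindent
{\bf Proof of Corollary \ref{cor_graph}.} Let $k:=\lfloor n/2\rfloor$. By Theorem \ref{th_poly}, the symmetric $k\times k$ matrices $M$ with zero diagonal and entries $\pm1$ elsewhere have more than $k^{ck}$ distinct spectra. Let $M_+$ and $M_-$ be the indicator matrices of the entries $+1$ and $-1$. Then
$$\begin{pmatrix}M_+&M_-\\ M_-&M_+\end{pmatrix}$$
is the adjacency matrix of a simple graph with $2k$ vertices. Its spectrum is the union of that of $M=M_+-M_-$ and that of $M_++M_-$, and the latter does not depend on $M$. We add an isolated vertex if $n$ is odd. The corollary follows.
\hfill$\square$

\end{document}
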